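\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\Coh}{\mathsf{Coh}}
\newcommand{\Db}{D^{\mathrm{b}}}
\newcommand{\Dqc}{D_{\mathrm{qc}}}
\newcommand{\Wext}{W_{\mathrm{ext}}}
\newcommand{\Wmin}{W_{\mathrm{min}}}
\newcommand{\Bext}{\mathbb{B}_{\mathrm{ext}}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\tame}{\mathrm{tame}}
\newcommand{\unip}{\mathrm{unip}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
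\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title[Exotic sheaves and the integral coherent Springer sheaf]{Multiplicative exotic sheaves and the integral coherent Springer sheaf}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The \emph{coherent Springer sheaf} is a complex on the moduli space of tame Langlands parameters, expected to correspond to compact induction from an Iwahori subgroup. It was conjectured by Ben-Zvi--Chen--Helm--Nadler, Hellmann and Zhu to be a sheaf in degree $0$. With coefficients of characteristic $0$, this is a theorem of Propp.

We prove the integral form of the conjecture for every unramified group, with no restriction on the characteristic of the coefficients: the unipotent and tame coherent Springer sheaves are flat, maximal Cohen--Macaulay sheaves over $\Z[1/q]$. The proof uses exotic sheaves on the Springer resolution of the unipotent variety, which we construct in every characteristic.
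\end{abstract}

\maketitle

\section{Introduction}

\subsection{The coherent Springer sheaf}
\label{ss:intro-def}

Fix an integer $q \geq 2$, and put $\Lambda=\Z[1/q]$. Let $G$ be a split connected reductive group over $\Lambda$, with Borel subgroup $B=T\ltimes U$. Let $\sigma$ be an automorphism of $G$ that preserves $B$ and $T$ and has finite order on $T$. In the main example, $G$ is dual to an unramified group over a local field whose residue field has $q$ elements, and $\sigma$ is the action of Frobenius. The scheme of tame Langlands parameters is
\[
Z_G=\{(\varphi,\tau)\in G\times G \mid \varphi\,\sigma(\tau)\,\varphi^{-1}=\tau^q\}.
\]
It is a flat local complete intersection over $\Lambda$, of relative dimension $\dim G$; see~\cite{dhkm,zhu}. The group $G$ acts on it by $g\cdot(\varphi,\tau)=(g\varphi\sigma(g)^{-1},g\tau g^{-1})$.

Imposing the same equation on $B\times B$, resp.~on $B\times U$, as an equation in $B$, resp.~in $U$, one obtains a derived scheme $Z_B^{\tame}$, resp.~$Z_B^{\unip}$. In general these have excess dimension, so the derived structure is nontrivial. The \emph{tame} and \emph{unipotent coherent Springer sheaves}
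\[
\cS^{\tame},\ \cS^{\unip}\ \in\ \Db\Coh(Z_G)
\]
are the direct images of the structure sheaves under the proper maps
\[
G\times^B Z_B^{\tame}\to Z_G \qquad\text{and}\qquad G\times^B Z_B^{\unip}\to Z_G .
\]
They descend to the stack $Z_G/G$.

The derived structure can contribute cohomology in negative degrees, and the direct image can contribute cohomology in positive degrees. It was nevertheless conjectured by Ben-Zvi--Chen--Helm--Nadler~\cite{bchn} and Hellmann~\cite{hellmann} in characteristic $0$, and by Zhu~\cite{zhu} with integral coefficients, that the coherent Springer sheaf is concentrated in degree $0$.

\subsection{Independence of the characteristic}

The main result of this paper is the integral conjecture.

\begin{thm}
\label{thm:intro-main}
The complexes $\cS^{\tame}$ and $\cS^{\unip}$ are concentrated in degree $0$. They are flat over $\Lambda$ and maximal Cohen--Macaulay on $Z_G$. The same holds after base change from $\Lambda$ to any field in which $q$ is invertible.
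\end{thm}

In characteristic $0$, the analogous statement for $q=1$ goes back to Ginzburg's work on the isospectral commuting variety~\cite{ginzburg}, which uses Hodge modules. The characteristic-$0$ conjecture was proved by Propp~\cite{propp}, using the tilting bundle of Bezrukavnikov--Mirkovi\'c~\cite{bm}; see also~\cite{zhu-tame}. That bundle exists in characteristic $\ell$ when $\ell$ exceeds the Coxeter number, so this range of primes may be known to experts. Apart from computations in small rank, we know of no earlier result over $\Lambda$ or at the remaining primes. Theorem~\ref{thm:intro-main} covers bad primes, and primes at which $q$ has any order.

\subsection{Exotic sheaves}

Our approach has points in common with the work of Achar, Hardesty and Riche on the Lusztig--Vogan bijection~\cite{ahr}. They compare characteristics by moving their problem from the nilpotent cone to the Springer resolution. There, the standard and costandard \emph{exotic sheaves} are obtained from the structure sheaf by braid group functors, and form dual exceptional sequences whatever the coefficients are. They then pass between fibers using the fact that a complex whose modular reduction lies in one degree is flat. We use exotic sheaves over fields, and the same flatness criterion in the last step.

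The exotic sheaves of~\cite{bez,mr,ahr} live on $G\times^B\mathrm{Lie}(U)$. The variety relevant here is $X=G\times^B U$, and in bad characteristic there is no Springer isomorphism between the two. We therefore construct exotic sheaves directly on $X$. Write $[q]$ for the map $X\to X$ induced by $u\mapsto u^q$. What we need from these objects is the following.

\begin{thm}
\label{thm:intro-generator}
Let $\bk$ be an algebraically closed field in which $q$ is invertible, and let $G$ be semisimple and simply connected over $\bk$. There is an object $\cE\in\Db\Coh^G(X)$ that generates $\Dqc(X)$ and satisfies
\[
\Ext^i_X(\cE,\cE)=0 \qquad\text{and}\qquad \Ext^i_X\bigl(\sigma^*\cE,\,[q]^*\cE\otimes\cO(\lambda)\bigr)=0
\]
for all $i>0$, all dominant weights $\lambda$, and all automorphisms $\sigma$ of $(G,B,T)$.
\end{thm}

Here $\Ext_X$ is computed without equivariance. The kernels that define our braid group action are the multiplicative analogues of those in~\cite{riche,br}. We obtain the braid relations by a rigidity argument that is insensitive to the characteristic. The description of exotic sheaves by braid functors, and their behavior under tensor product with modules with a good filtration, follow Mautner--Riche~\cite{mr}. The idea of bounding the coherent Springer sheaf by means of a generator with no higher self-extensions is Propp's.

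\subsection{Motivation}

In the categorical local Langlands program, $\cS^{\unip}$ and $\cS^{\tame}$ should correspond to the compact inductions of the trivial representation from an Iwahori subgroup and from its pro-unipotent radical~\cite{zhu}. Their completed stalks are then local models for patched modules in the Taylor--Wiles method, which are flat and maximal Cohen--Macaulay. Theorem~\ref{thm:intro-main} proves these two properties locally, including in the Taylor--Wiles case $q\equiv1 \pmod\ell$. We do not treat ramified groups, or the separate conjecture that describes the endomorphisms of these sheaves.

\subsection{Contents of the paper}

Section~\ref{sec:notation} expresses the coherent Springer sheaf in terms of fixed points and collects facts about line bundles on $X$. The braid group action is constructed in Section~\ref{sec:braid}. Section~\ref{sec:exotic} introduces exotic sheaves and proves Theorem~\ref{thm:intro-generator}, and Section~\ref{sec:proof} proves Theorem~\ref{thm:intro-main}.

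\subsection{Convention}

Direct images, inverse images and tensor products of complexes are derived. A complex is \emph{connective} if its cohomology vanishes in positive degrees. The structure sheaf of a diagonal is denoted $\cO_\diag$.

\section{Notation and preliminaries}
\label{sec:notation}

\subsection{Reductive groups}

Let $\bX$ be the character lattice of $T$, and $W$ the Weyl group. We declare the roots of $B$ to be negative. A weight $\lambda\in\bX$ defines a line bundle $\cO(\lambda)$ on $G/B$, which has nonzero sections exactly when $\lambda$ is dominant. We keep this notation for its pullback to any scheme over $G/B$, and write $\cO(\lambda,\mu)$ for $\cO(\lambda)\boxtimes\cO(\mu)$.

Let $T_q\subset T$ be the kernel of $t\mapsto\sigma(t)t^{-q}$. This group scheme is finite and flat over $\Lambda$. Its order is $|\det(\sigma-q\mid\bX)|$, which is prime to $q$.

\subsection{Fixed points}
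\label{ss:fixed}

Let $R$ be a noetherian $\Lambda$-algebra. For $t\in T(R)$, consider the smooth $R$-scheme
\[
X_t=G\times^B tU=\{(\tau,gB)\mid g^{-1}\tau g\in tU\}.
\]
In particular $X=X_1$. If $t\in T_q(R)$, we have two maps $X_t\to X_{t^q}$, given by
\[
\sigma(\tau,gB)=(\sigma(\tau),\sigma(g)B) \qquad\text{and}\qquad [q](\tau,gB)=(\tau^q,gB).
\]
Taking products over $R$, define
\begin{align*}
a_t&: G\times X_t\to X_{t^q}\times X_{t^q}, & (\varphi,x)&\mapsto(\varphi\cdot\sigma(x),[q](x)),\\
\pi&: G\times X_t\to G\times G, & (\varphi,(\tau,gB))&\mapsto(\varphi,\tau).
\end{align*}
The map $\pi$ is proper. We set
\[
\cM_t=a_t^*\cO_\diag,\qquad \cS_t(\lambda)=\pi_*(\cM_t\otimes\cO(\lambda)),\qquad \cS_t=\cS_t(0).
\]
These are perfect complexes, and their formation commutes with derived base change in $R$.

The composition of $a_t$ with the projection to $G/B\times G/B$ is smooth, and the preimage of the diagonal of $G/B$ is $G\times^B(B\times tU)$. On this subscheme, $a_t$ is induced by the two maps $B\times tU\to t^qU$ sending $(\varphi,\tau)$ to $\varphi\sigma(\tau)\varphi^{-1}$ and to $\tau^q$. So $\cM_t$ is the structure sheaf of $G\times^B Z_{B,t}$, where $Z_{B,t}$ is the derived equalizer of these two maps.

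For $R=\Lambda$ and $t=1$ we have $Z_{B,t}=Z_B^\unip$. For $R=\cO(T_q)$ and $t$ the universal point we have $Z_{B,t}=Z_B^\tame$, because the $T$-component of the defining equation cuts out $T_q\subset T$ with the expected codimension. Thus, for these two choices, the direct image of $\cS_t$ on $G\times_\Lambda G$ is that of $\cS^\unip$, resp.~$\cS^\tame$, under the closed embedding of $Z_G$.

\subsection{Line bundles}
\label{ss:line-bundles}

From here to the end of Section~\ref{sec:exotic}, we work over an algebraically closed field $\bk$ of any characteristic, and $G$ is semisimple and simply connected. Let $\rho$ be the half-sum of the positive roots. Put
\[
\sD=\Db\Coh^G(X)\cong\Db\Coh^B(U).
\]
Unadorned $\Hom$ and $\RHom$ refer to $\sD$. For a parabolic subgroup $P$ with unipotent radical $U_P$, the canonical bundle of $G\times^PU_P$ is equivariantly trivial~\cite[\S2]{klt}. This applies in particular to $X$.

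\begin{lem}
\label{lem:line}
\begin{enumerate}
\item The line bundles $\cO(\lambda)$ generate $\sD$.\label{it:generate}
\item We have $\RHom(\cO(\lambda),\cO(\mu))=0$ unless $\lambda-\mu$ is a sum of positive roots, and $\RHom(\cO(\lambda),\cO(\lambda))=\bk$.\label{it:line-hom}
\end{enumerate}
\end{lem}

\begin{proof}
For~\eqref{it:generate} we argue as in~\cite[\S4.1]{ahr}. The sum of the positive coroots makes $\bk[U]$ a positively graded polynomial ring. Hence every finitely generated $B$-equivariant $\bk[U]$-module has a finite resolution by equivariant modules that are free of finite rank. In such a free module, take a weight vector of minimal degree. It is fixed by $U$, since $U$ lowers degrees, and it is part of a basis. By induction on the rank, the module is filtered by line bundles.

The complex in~\eqref{it:line-hom} is $R\Gamma(B,\bk[U]\otimes\bk_{\mu-\lambda})$. It is computed by the $T$-invariants of the Hochschild complex of $U$, whose terms are $\bk[U]^{\otimes(i+1)}\otimes\bk_{\mu-\lambda}$. All weights of $\bk[U]$ are sums of positive roots, and its zero weight space is $\bk$. The claim follows.
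\end{proof}

The next statement uses the theory of excellent filtrations. A \emph{dual Joseph module} is the $B$-module of sections of a dominant line bundle on a Schubert variety. A \emph{minimal relative Schubert module} is the submodule of sections that vanish on the boundary. An \emph{excellent filtration} is a filtration by dual Joseph modules. The following facts hold in every characteristic.
\begin{enumerate}
\item[(a)] The $B\times B$-module $\bk[B]$ has an exhaustive increasing filtration whose subquotients have the form $P\boxtimes Q$, with $P$ a dual Joseph module and $Q$ a minimal relative Schubert module~\cite[Theorem~1.13]{vdk1}.
\item[(b)] For any two such modules, $\sH^i(B,P\otimes Q)=0$ for $i>0$; see~\cite{vdk1} or~\cite[Chapter~3]{vdk2}.
\item[(c)] Modules with an excellent filtration are stable under tensor product with dominant characters, and with $G$-modules that have a good filtration; see~\cite{mathieu} and~\cite[Chapters~5--6]{vdk2}.
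\end{enumerate}

\begin{prop}
\label{prop:dominant}
Let $\lambda$ be dominant, and let $N$ be a finite-dimensional $G$-module with a good filtration. Then $\RHom(\cO,\cO(\lambda)\otimes N)$ is connective.
\end{prop}

\begin{proof}
Let $B$ act on $\bk[B]$ by conjugation. By (a)--(c), the module $\bk[B]\otimes\bk_\lambda\otimes N$ has no higher $B$-cohomology. If $\chi_1,\dots,\chi_r$ is a basis of $\bX$, then $U\subset B$ is cut out by the regular sequence of invariant functions $\chi_i-1$. The Koszul complex is therefore a finite left resolution of $\bk[U]\otimes\bk_\lambda\otimes N$ by acyclic $B$-modules, and this module is acyclic too.
\end{proof}

\section{The affine braid group action}
\label{sec:braid}

\subsection{Integral transforms}

By a \emph{kernel} we mean an object $\cK\in\Db\Coh^G(X\times X)$ supported on the set of pairs of points with the same image in $G$. This set is proper over both factors, so $\cK$ defines a functor
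\[
\Phi_\cK(\cF)=p_{2*}(\cK\otimes p_1^*\cF)
\]
on $\sD$, and also on $\Dqc(X)$. Such functors are closed under composition, and commute with tensor product by $G$-modules. An example is $\theta_\lambda=(-)\otimes\cO(\lambda)$.

\begin{lem}
\label{lem:rigid}
If $\cK$ is a kernel such that $\Phi_\cK(\cO(j\rho))\cong\cO(j\rho)$ for all $j\geq1$, then $\Phi_\cK\cong\id$.
\end{lem}

\begin{proof}
On the support of $\cK$, the map $p_2$ is projective and $\cO(\rho,0)$ is relatively ample. For $j\gg0$ we thus have
\[
\sH^i\bigl(\Phi_\cK(\cO(j\rho))\bigr)\cong p_{2*}\bigl(\sH^i(\cK)\otimes\cO(j\rho,0)\bigr),
\]
and this is nonzero if $\sH^i(\cK)$ is. So $\cK$ is a sheaf. As these direct images are line bundles for all large $j$, the sheaf $\cK$ is flat over the second factor, with Hilbert polynomial $1$. Its support is then finite over that factor and $p_{2*}\cK$ is a line bundle. It follows that $\cK$ is a line bundle on the graph of a morphism $f:X\to X$.

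The map $X\to G$ is invariant under $f$. It is injective on a dense open subset of $X$, and this subset is a union of fibers, because a regular unipotent element lies in a unique Borel subgroup. Hence $f=\id$. Taking $j=1$ shows that the line bundle is trivial.
\end{proof}

\subsection{Simple reflections}

Let $s$ be the reflection in a simple root $\alpha$, and let $P\supset B$ be the corresponding minimal parabolic subgroup. Put
\[
X_s=G\times^BU_P,\qquad Y_s=G\times^PU_P,\qquad E_s=X_s\times_{Y_s}X_s\subset X\times X.
\]
Since $U/U_P\cong\bk_{-\alpha}$ as a $B$-variety, $X_s$ is a divisor in $X$ with ideal sheaf $\cO(\alpha)$. The map $X_s\to Y_s$ is a base change of the $\mathbb{P}^1$-bundle $G/B\to G/P$. So $E_s$ is smooth of dimension $\dim X$, and its diagonal $X_s\subset E_s$ is a divisor with ideal sheaf $\cO(-\rho,\rho-\alpha)$.

Let $Z_s$ be the union of $E_s$ and the diagonal of $X$. The scheme-theoretic intersection of these two components is $X_s$, so there are exact sequences
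\begin{gather*}
0\to\cO_{E_s}(-\rho,\rho-\alpha)\to\cO_{Z_s}\to\cO_\diag\to0,\\
0\to\cO_\diag\to\cO_{Z_s}(-\rho,\rho-\alpha)\to\cO_{E_s}(-\rho,\rho-\alpha)\to0.
\end{gather*}
Denote by $\Phi_s$, $\Phi'_s$ and $\Psi_s$ the functors with kernels $\cO_{Z_s}$, $\cO_{Z_s}(-\rho,\rho-\alpha)$ and $\cO_{E_s}(-\rho,\rho-\alpha)$ respectively. For $\cF\in\sD$ we obtain distinguished triangles
\begin{equation}
\label{eqn:triangles}
\Psi_s\cF\to\Phi_s\cF\to\cF\xrightarrow{[1]},\qquad \cF\to\Phi'_s\cF\to\Psi_s\cF\xrightarrow{[1]}.
\end{equation}

The two projections $Z_s\to G/P$ agree. Hence $\cO(\mu,-\mu)$ is trivial on $Z_s$ whenever $\la\mu,\alpha^\vee\ra=0$, and consequently
\begin{equation}
\label{eqn:bernstein}
\begin{aligned}
\Phi_s\theta_\lambda&\cong\theta_\lambda\Phi_s &&\text{if }\la\lambda,\alpha^\vee\ra=0,\\
\Phi'_s&\cong\theta_{\lambda-\alpha}\Phi_s\theta_{-\lambda} &&\text{if }\la\lambda,\alpha^\vee\ra=1.
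\end{aligned}
\end{equation}

Let $\lambda\in\bX$ and $m=\la\lambda,\alpha^\vee\ra$. The object $\Psi_s\cO(\lambda)$ is the tensor product of $\cO_{X_s}(\rho-\alpha)$ with the complex associated with $R\Gamma(P/B,\cO(\lambda-\rho))$. It vanishes if $m=0$. Otherwise it has a filtration with subquotients
\begin{equation}
\label{eqn:psi}
\begin{aligned}
&\cO_{X_s}(\lambda-j\alpha), && 1\leq j\leq m, &&\text{if } m>0,\\
&\cO_{X_s}(\lambda+j\alpha)[-1], && 0\leq j<-m, &&\text{if } m<0.
\end{aligned}
\end{equation}

\begin{prop}
\label{prop:equivalence}
The functors $\Phi_s$ and $\Phi'_s$ are mutually inverse equivalences of $\sD$.
\end{prop}

\begin{proof}
The complete local rings of $Z_s$ along $X_s$ have the form $A[[x,y]]/(xy)$ with $A$ regular. So $Z_s$ is Gorenstein, and $\omega_{Z_s}$ restricts on each component to the canonical bundle twisted by the divisor $X_s$. This gives $\cO(-\alpha)$ on the diagonal. Since $\omega_{E_s}\cong\cO(-\alpha,-\alpha)$, it gives $\cO(\rho-\alpha,-\rho)$ on $E_s$. Invariant functions on $X_s$ are constant, so after rescaling these isomorphisms glue to
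\[
\omega_{Z_s}\cong\cO_{Z_s}(\rho-\alpha,-\rho).
\]
As $\omega_X$ is trivial and $Z_s$ is symmetric, Grothendieck duality shows that $\Phi'_s$ is right adjoint to $\Phi_s$. This holds both on $\sD$ and on $\Dqc(X)$, compatibly.

If $\la\lambda,\alpha^\vee\ra=0$, both functors fix $\cO(\lambda)$, by~\eqref{eqn:triangles}. Using~\eqref{eqn:bernstein}, we deduce that
\begin{align*}
\Phi_s\cO(\lambda)&\cong\cO(\lambda+\alpha) &&\text{if }\la\lambda,\alpha^\vee\ra=-1,\\
\Phi'_s\cO(\lambda)&\cong\cO(\lambda-\alpha) &&\text{if }\la\lambda,\alpha^\vee\ra=1.
\end{align*}
So if $\la\lambda,\alpha^\vee\ra\in\{-1,0\}$, the unit $\cO(\lambda)\to\Phi'_s\Phi_s\cO(\lambda)$ is a nonzero equivariant endomorphism of $\cO(\lambda)$. By Lemma~\ref{lem:line}\eqref{it:line-hom} it is an isomorphism. These line bundles generate $\Dqc(X)$, because $X$ is affine over $G/B$, which is a $\mathbb{P}^1$-bundle over the projective variety $G/P$. The unit is therefore an isomorphism on all objects. The counit is treated in the same way, with $\la\lambda,\alpha^\vee\ra\in\{0,1\}$.
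\end{proof}

\subsection{Braid relations}

Fix a $W$-invariant Euclidean norm on $\mathbb{R}\otimes\bX$. For $r\geq 0$, let $\sD^{<r}\subset\sD$ be the thick subcategory generated by the $\cO(\mu)$ with $|\mu|<r$.

\begin{lem}
\label{lem:norm}
\begin{enumerate}
\item The subcategory $\sD^{<r}$ is stable under $\Phi_s$ and $\Phi'_s$.\label{it:norm-stable}
\item If $\la\lambda,\alpha^\vee\ra>0$, then $\Phi'_s\cO(\lambda)\cong\cO(s\lambda)$ in $\sD/\sD^{<|\lambda|}$.\label{it:norm-reflect}
\item If $\lambda$ is dominant, then $\RHom(\cF,\cO(\lambda))=0$ for all $\cF\in\sD^{<|\lambda|}$.\label{it:norm-perp}
\end{enumerate}
\end{lem}

\begin{proof}
The sheaf $\cO_{X_s}(\nu)$ is the cone of a map $\cO(\nu+\alpha)\to\cO(\nu)$. By~\eqref{eqn:psi}, $\Psi_s\cO(\mu)$ is thus generated by line bundles whose weights lie on the segment from $\mu$ to $s\mu$. Together with~\eqref{eqn:triangles}, this proves~\eqref{it:norm-stable}.

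For~\eqref{it:norm-reflect}, let $m=\la\lambda,\alpha^\vee\ra$. The case $m=1$ was seen above, so assume $m\geq2$. Write $\Phi'_s=\theta_{\rho-\alpha}\Phi_s\theta_{-\rho}$, and apply~\eqref{eqn:triangles} and~\eqref{eqn:psi} to $\cO(\lambda-\rho)$. We find that $\Phi'_s\cO(\lambda)$ is an iterated extension of $\cO(\lambda-\alpha)$ and the sheaves $\cO_{X_s}(\lambda-j\alpha)$ with $2\leq j\leq m$. The weights $\lambda-j\alpha$ with $0<j<m$ are shorter than $\lambda$. So only the term $j=m$ survives in the quotient, where it is isomorphic to $\cO(s\lambda)$.

Finally, if $\lambda$ is dominant and $\mu-\lambda$ is a sum of positive roots, then $|\mu|\geq|\lambda|$. Hence~\eqref{it:norm-perp} follows from Lemma~\ref{lem:line}\eqref{it:line-hom}.
\end{proof}

\begin{prop}
\label{prop:braid}
The functors $\Phi_s$ satisfy the braid relations of $W$, up to isomorphism.
\end{prop}

\begin{proof}
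Take two reduced expressions for an element $w\in W$, and let $\Theta_1$ and $\Theta_2$ be the corresponding compositions of the functors $\Phi'_s$. Let $\lambda$ be regular and dominant. Applying Lemma~\ref{lem:norm}\eqref{it:norm-reflect} repeatedly, we see that both $\Theta_i\cO(\lambda)$ become isomorphic to $\cO(w\lambda)$ in $\sD/\sD^{<|\lambda|}$. By parts~\eqref{it:norm-stable} and~\eqref{it:norm-perp}, both lie in the right orthogonal of $\sD^{<|\lambda|}$, on which the quotient functor is fully faithful. Hence $\Theta_1\cO(\lambda)\cong\Theta_2\cO(\lambda)$. Lemma~\ref{lem:rigid} now gives $\Theta_2^{-1}\Theta_1\cong\id$.
\end{proof}

Let $\Wext=W\ltimes\bX$ be the extended affine Weyl group, with its length function $\ell$, and write $t_\lambda$ for translation by $\lambda$. Its braid group $\Bext$ has generators $T_w$ for $w\in\Wext$, with relations $T_vT_w=T_{vw}$ whenever lengths add. It also has the Bernstein presentation (see the appendix to~\cite{riche}, or~\cite[\S1.1]{br}). There the generators are the $T_s$ for simple reflections $s=s_\alpha\in W$, and elements $\vartheta_\lambda$ for $\lambda\in\bX$, with $\vartheta_\lambda=T_{t_\lambda}$ when $\lambda$ is dominant. The relations are the braid relations of $W$, together with $\vartheta_\lambda\vartheta_\mu=\vartheta_{\lambda+\mu}$ and
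\[
T_s\vartheta_\lambda=\vartheta_\lambda T_s\ \text{ if }\la\lambda,\alpha^\vee\ra=0,\qquad
\vartheta_\lambda=T_s\vartheta_{\lambda-\alpha}T_s\ \text{ if }\la\lambda,\alpha^\vee\ra=1.
\]

\begin{cor}
\label{cor:action}
There is a right action $\cF\mapsto\cF\cdot b$ of $\Bext$ on $\sD$, up to isomorphism of functors, in which $T_s$ acts by $\Phi_s$ and $\vartheta_\lambda$ acts by $\theta_\lambda$. It commutes with tensor product by $G$-modules, and $\cO\cdot T_v\cong\cO$ for $v\in W$.

For every simple reflection $s\in\Wext$, finite or affine, and every $\cF\in\sD$, there exist an object $\cF_s$ and distinguished triangles
\begin{equation}
\label{eqn:quadratic}
\cF_s\to\cF\cdot T_s\to\cF\xrightarrow{[1]},\qquad \cF\to\cF\cdot T_s^{-1}\to\cF_s\xrightarrow{[1]}.
\end{equation}
\end{cor}

\begin{proof}
The set of Bernstein relations is invariant under reversal of words. The relations hold by~\eqref{eqn:bernstein} and Propositions~\ref{prop:equivalence} and~\ref{prop:braid}, and we have already seen that $\Phi_s\cO\cong\cO$.

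For finite $s$, the triangles are those of~\eqref{eqn:triangles}. If $s$ is affine, then $T_s$ is conjugate in $\Bext$ to some $T_{s'}$ with $s'$ finite. Indeed, $s$ is joined to a finite node of the Coxeter graph by a simple edge, except in Coxeter types $\widetilde{A}_1$ and $\widetilde{C}_n$. In those types it is moved to a finite node by an element of length $0$, since $\bX$ is the full weight lattice. Conjugating the triangles for $s'$ gives those for $s$.
\end{proof}

\section{Multiplicative exotic sheaves}
\label{sec:exotic}

\subsection{Standard and costandard objects}

As in~\cite{mr,ahr}, for $w\in\Wext$ we put
\[
\nabla_w=\cO\cdot T_w\qquad\text{and}\qquad\Delta_w=\cO\cdot(T_{w^{-1}})^{-1}.
\]
These objects depend only on the coset $Ww$. Let $\Wmin$ be the set of minimal representatives of these cosets. Let $\sC^\nabla$ be the closure under extensions of the objects $\nabla_w[i]$ with $i\geq0$, and $\sC^\Delta$ that of the objects $\Delta_w[i]$ with $i\leq0$.

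\begin{lem}
\label{lem:sections}
Let $w\in Wt_\lambda W$ with $\lambda$ dominant, and let $N$ be a finite-dimensional $G$-module. Then
\[
\RHom(\cO,\nabla_w\otimes N)\cong\RHom(\cO,\cO(\lambda)\otimes N).
\]
In particular, $\RHom(\cO,\nabla_w)$ is $\bk$ if $w\in W$, and vanishes otherwise.
\end{lem}

\begin{proof}
For a simple reflection $s$ we have $T_{sw}=T_s^{\pm1}T_w$ and $T_{ws}=T_wT_s^{\pm1}$. Thus $T_w=b\,\vartheta_\lambda\,b'$, with $b$ and $b'$ in the braid group of $W$. Since $b$ and $b'$ fix $\cO$, the isomorphism follows. The last assertion comes from Lemma~\ref{lem:line}\eqref{it:line-hom}.
\end{proof}

\begin{prop}
\label{prop:positivity}
\begin{enumerate}
\item The class $\sC^\nabla$ is stable under every $T_w$. In particular, it is stable under $\theta_\lambda$ for $\lambda$ dominant.\label{it:pos-stable}
\item If $\cF\in\sC^\Delta$ and $\cG\in\sC^\nabla$, then $\Ext^i_X(\cF,\cG)=0$ for all $i>0$.\label{it:pos-ext}
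\end{enumerate}
\end{prop}

\begin{proof}
\eqref{it:pos-stable} Elements of length $0$ permute the $\nabla_y$. Let $s$ be a simple reflection. If $ys>y$, then $\nabla_y\cdot T_s\cong\nabla_{ys}$. If $ys<y$, then $\nabla_y\cdot T_s^{-1}\cong\nabla_{ys}$, and~\eqref{eqn:quadratic} becomes
\begin{equation}
\label{eqn:descent}
(\nabla_y)_s\to\nabla_y\cdot T_s\to\nabla_y\xrightarrow{[1]},\qquad \nabla_y\to\nabla_{ys}\to(\nabla_y)_s\xrightarrow{[1]}.
\end{equation}
So $\nabla_y\cdot T_s$ is an iterated extension of $\nabla_{ys}$, $\nabla_y[1]$ and $\nabla_y$.

\eqref{it:pos-ext} We may assume that $\cF=\Delta_x$ and $\cG=\nabla_y$. Let $N$ be a finite-dimensional module with a good filtration. The complex
\[
\RHom(\Delta_x,\nabla_y\otimes N)\cong\RHom\bigl(\cO,(\nabla_y\cdot T_{x^{-1}})\otimes N\bigr)
\]
is connective, by part~\eqref{it:pos-stable}, Lemma~\ref{lem:sections} and Proposition~\ref{prop:dominant}. The regular representation $\bk[G]$ is an increasing union of such modules $N$; see~\cite[II.4.20]{jantzen}. The group $\Ext^i_X(\cF,\cG)$ is the colimit of the corresponding groups $\Hom(\cF,\cG\otimes N[i])$, so it vanishes for $i>0$.
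\end{proof}

\subsection{Exceptional sequences}

\begin{prop}
\label{prop:dual}
For $x,y\in\Wmin$, the complex $\RHom(\Delta_x,\nabla_y)$ is $\bk$ if $x=y$, and vanishes otherwise.
\end{prop}

\begin{proof}
We use induction on $\ell(x)$. If $\ell(x)=0$, the complex is $\RHom(\cO,\nabla_{yx^{-1}})$, and Lemma~\ref{lem:sections} applies. Otherwise choose a simple reflection $s$ with $xs<x$. Then $xs\in\Wmin$ and $\Delta_x\cong\Delta_{xs}\cdot T_s^{-1}$, so
\[
\RHom(\Delta_x,\nabla_y)\cong\RHom(\Delta_{xs},\nabla_y\cdot T_s).
\]
Suppose that $ys>y$. Then $y\neq x$, hence $Wys\neq Wxs$. The right-hand side is $\RHom(\Delta_{xs},\nabla_{ys})$, which vanishes by induction.

Suppose that $ys<y$. Then $y\neq xs$, so $\RHom(\Delta_{xs},\nabla_y)=0$. By~\eqref{eqn:descent}, the right-hand side is again $\RHom(\Delta_{xs},\nabla_{ys})$. Since $ys\in\Wmin$, we conclude by induction.
\end{proof}

Let $\sD_m$ be the thick subcategory generated by the finitely many $\nabla_x$ with $\ell(x)\leq m$. We set $\sD_{-1}=0$.

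\begin{lem}
\label{lem:length}
\begin{enumerate}
\item The category $\sD$ is the union of the $\sD_m$.\label{it:len-union}
\item If $x\in\Wmin$ has length $m$, then $\Delta_x\cong\nabla_x$ in $\sD/\sD_{m-1}$. Moreover,
\[
\RHom(\Delta_x,\cF)=0=\RHom(\cF,\nabla_x)\qquad\text{for all }\cF\in\sD_{m-1}.
\]\label{it:len-iso}
\item If $x,y\in\Wmin$ and $\ell(y)\leq\ell(x)$, then $\RHom(\Delta_x,\Delta_y)$ is $\bk$ if $x=y$, and vanishes otherwise.\label{it:len-delta}
\item If $\Hom(\Delta_x,\cF[i])=0$ for all $x$ and all $i>0$, then $\cF\in\sC^\nabla$.\label{it:len-criterion}
\end{enumerate}
\end{lem}

\begin{proof}
By~\eqref{eqn:quadratic}, the objects $\cF\cdot T_s$ and $\cF\cdot T_s^{-1}$ are isomorphic modulo $\cF$. When $\cF=\nabla_y$, one of them is $\nabla_{ys}$. Hence $\sD_m\cdot T_s^{\pm1}\subset\sD_{m+1}$. The union of the $\sD_m$ is therefore stable under $\Bext$. It contains all the line bundles $\cO(\lambda)$, and~\eqref{it:len-union} follows from Lemma~\ref{lem:line}\eqref{it:generate}.

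We prove the first claim in~\eqref{it:len-iso} by induction, the case $m=0$ being clear. If $xs<x$, then modulo $\sD_{m-1}$ we have
\[
\Delta_x\cong\Delta_{xs}\cdot T_s^{-1}\cong\nabla_{xs}\cdot T_s^{-1}\cong\nabla_{xs}\cdot T_s\cong\nabla_x.
\]
It follows that $\sD_m$ is also generated by the $\Delta_x$ with $\ell(x)\leq m$. The two vanishing statements now come from Proposition~\ref{prop:dual}. They imply that morphisms out of $\Delta_x$, and morphisms into $\nabla_x$, may be computed in $\sD/\sD_{m-1}$. This gives~\eqref{it:len-delta}.

For~\eqref{it:len-criterion}, let $\cF\in\sD_m$, and use induction on $m$. By what precedes, the objects $\nabla_x$ with $x\in\Wmin$ of length $m$ are exceptional and pairwise orthogonal in $\sD_m/\sD_{m-1}$. So in this quotient $\cF$ is isomorphic to a sum $\bigoplus_x\nabla_x\otimes V_x$, where the $V_x$ are graded vector spaces. This isomorphism comes from a triangle
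\[
\cF'\to\cF\to\bigoplus_x\nabla_x\otimes V_x\xrightarrow{[1]}\qquad\text{with }\cF'\in\sD_{m-1}.
\]
We have $V_x\cong\RHom(\Delta_x,\cF)$, so the third term lies in $\sC^\nabla$. For $\ell(y)<m$ we have $\RHom(\Delta_y,\cF')\cong\RHom(\Delta_y,\cF)$. So $\cF'$ satisfies the hypothesis, and lies in $\sC^\nabla$ by induction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:intro-generator}}

The next lemma is the derived version of Ringel's construction of tilting modules; compare~\cite{ah}.

\begin{lem}
\label{lem:silting}
For each $x\in\Wmin$ of length $m$, there is an object $\cT_x\in\sC^\Delta\cap\sC^\nabla$ that is isomorphic to $\Delta_x$ in $\sD/\sD_{m-1}$.
\end{lem}

\begin{proof}
For $j=m,m-1,\dots,0$, we construct $\cF_j\in\sC^\Delta$ such that $\Hom(\Delta_y,\cF_j[i])=0$ for all $i>0$ and all $y\in\Wmin$ of length at least $j$. By Lemma~\ref{lem:length}\eqref{it:len-delta}, we may take $\cF_m=\Delta_x$. Given $\cF_{j+1}$, let $\cF_j$ be the cone of the evaluation map
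\[
\bigoplus_{\substack{y\in\Wmin\\ \ell(y)=j}}\ \bigoplus_{i>0}\ \Delta_y[-i]\otimes\Hom(\Delta_y[-i],\cF_{j+1})\longrightarrow\cF_{j+1}.
\]
The sum is finite, by Proposition~\ref{prop:dual} and Lemma~\ref{lem:length}\eqref{it:len-union}. The cone is an extension of $\cF_{j+1}$ and objects $\Delta_y[1-i]$ with $i>0$, so it lies in $\sC^\Delta$. It has the required vanishing property by Lemma~\ref{lem:length}\eqref{it:len-delta}. Finally, $\cT_x=\cF_0$ lies in $\sC^\nabla$ by Lemma~\ref{lem:length}\eqref{it:len-criterion}.
\end{proof}

The line bundles $\cO(j\rho)$ with $0\leq j\leq\dim G/B$ generate $\Dqc(X)$. Choose $m$ so that $\sD_m$ contains them, and let $\cE$ be the sum of the $\cT_x$ with $\ell(x)\leq m$. Then $\cE$ generates $\sD_m$ as a thick subcategory, so it generates $\Dqc(X)$. Since $\cE\in\sC^\Delta\cap\sC^\nabla$, Proposition~\ref{prop:positivity}\eqref{it:pos-ext} gives $\Ext^i_X(\cE,\cE)=0$ for $i>0$.

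The map $u\mapsto u^q$ is an automorphism of the variety $U$. In characteristic $0$ this is seen using the logarithm, and otherwise it holds because $q$ is prime to the exponent of $U$. So $[q]$ is a $G$-equivariant automorphism of $X$ over $G/B$, and $[q]\times[q]$ preserves every $Z_s$. It follows that $[q]^*$ commutes with the action of $\Bext$, and thus fixes every $\nabla_w$. In view of Proposition~\ref{prop:positivity}\eqref{it:pos-stable}, we obtain $[q]^*\cE\otimes\cO(\lambda)\in\sC^\nabla$ for $\lambda$ dominant.

Similarly, $\sigma$ permutes the varieties $Z_s$ and the line bundles $\cO(\mu)$ according to an automorphism of the based root datum. Such an automorphism preserves lengths in $\Wext$. Hence $\sigma^*$ permutes the $\Delta_w$, and $\sigma^*\cE\in\sC^\Delta$. A second application of Proposition~\ref{prop:positivity}\eqref{it:pos-ext} completes the proof of Theorem~\ref{thm:intro-generator}.

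\section{Concentration of the coherent Springer sheaf}
\label{sec:proof}

\subsection{Statement}

We return to an arbitrary reductive group $G$, and to the notation of~\S\ref{ss:fixed}. Put $d=\dim G$. Theorem~\ref{thm:intro-main} will be deduced from the following result over fields.

\begin{thm}
\label{thm:field}
Let $\bk$ be an algebraically closed field in which $q$ is invertible, and let $t\in T_q(\bk)$. For $\lambda$ dominant, $\cS_t(\lambda)$ is concentrated in degrees $\leq0$, and $\cS_t(-\lambda)$ is concentrated in degrees $\geq0$. The complex $\cS_t$ is a Cohen--Macaulay sheaf of pure dimension $d$.
\end{thm}

Since $G\times G$ is affine, the first assertion says that
\begin{equation}
\label{eqn:goal}
R\Gamma\bigl(G\times X_t,\cM_t\otimes\cO(\lambda)\bigr)\quad\text{is connective.}
\end{equation}
We prove this first, for any automorphism $\sigma$ of $(G,B,T)$ over $\bk$ that has finite order on $T$.

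\subsection{The unipotent case}
\label{ss:unipotent}

Let $t=1$. The variety $X$ depends only on the adjoint group $G_{\mathrm{ad}}$. The complex in~\eqref{eqn:goal} is obtained from the corresponding complex for $G_{\mathrm{ad}}$, formed with the same line bundle on $X$, by base change along the faithfully flat map $G\to G_{\mathrm{ad}}$. The same holds for the simply connected cover of $G_{\mathrm{ad}}$, to which $\sigma$ lifts. We may therefore assume that $G$ is semisimple and simply connected.

Let $\cE$ be as in Theorem~\ref{thm:intro-generator}. Then $\cG=\cE^\vee\boxtimes\cE$ is a compact generator of $\Dqc(X\times X)$, by~\cite[\S3.4]{bvdb}. So $\RHom_{X\times X}(\cG,-)$ identifies this category with the derived category of the dg algebra $A=\RHom_{X\times X}(\cG,\cG)$. By the K\"unneth formula, $A$ is connective. The $A$-module that corresponds to $\cO_\diag$ is
\[
\RHom_{X\times X}(\cG,\cO_\diag)\cong\RHom_X(\cE,\cE),
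\]
which is connective as well. It therefore has a semifree resolution with generators in degrees $\leq0$. In other words, $\cO_\diag$ is a homotopy colimit of iterated extensions of direct sums of objects $\cG[j]$ with $j\geq0$.

The functor $R\Gamma(G\times X,a_1^*(-)\otimes\cO(\lambda))$ is triangulated and commutes with direct sums. So it is enough to show that its value on $\cG$ is connective. Since $\cE$ is $G$-equivariant, we have
\[
a_1^*\cG\cong\cO_G\boxtimes\bigl(\sigma^*\cE^\vee\otimes[q]^*\cE\bigr).
\]
The value in question is thus
\[
\bk[G]\otimes\RHom_X\bigl(\sigma^*\cE,[q]^*\cE\otimes\cO(\lambda)\bigr),
\]
which is connective by Theorem~\ref{thm:intro-generator}. This proves~\eqref{eqn:goal} for $t=1$.

\subsection{Passage to a centralizer}

Let $t\in T_q(\bk)$ be arbitrary, and let $H$ be the identity component of its centralizer. This is a reductive group with Borel subgroup $B_H=B\cap H=T\ltimes U_H$. The order of $t$ is prime to $q$, so $t$ and $\sigma(t)=t^q$ have the same centralizer. Hence $\sigma$ preserves $(H,B_H,T)$.

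The conjugation map $B\times^{B_H}tU_H\to tU$ is bijective, by the Jordan decomposition in $B$. It is also \'etale, because $\mathrm{Ad}(tu)-1$ is invertible on $\mathrm{Lie}(B)/\mathrm{Lie}(B_H)$ for $u\in U_H$. So it is an isomorphism. Writing $X^H=H\times^{B_H}U_H$, we obtain
\begin{equation}
\label{eqn:jordan}
X_t\cong G\times^HX^H,
\end{equation}
and likewise for $X_{t^q}$. In these terms,
\[
a_t(\varphi,[g,y])=\bigl([\varphi\sigma(g),\sigma(y)],\ [g,[q](y)]\bigr).
\]

The composition of $a_t$ with the projection to $G/H\times G/H$ is smooth. The preimage of the diagonal of $G/H$ is $G\times^H(H\times X^H)$, embedded by
\[
[g,h,y]\mapsto(gh\sigma(g)^{-1},[g,y]).
\]
On this subvariety, $a_t$ is induced by the map $a_1$ for the group $H$. Hence $\cM_t$ is the direct image of the complex on $G\times^H(H\times X^H)$ induced from the complex $\cM_1$ for $H$.

Push $\cM_t\otimes\cO(\lambda)$ forward to $G/H$, and then pull it back to $G$. By flat base change, the result is the tensor product of $\cO_G$ with the complex~\eqref{eqn:goal} for the group $H$ and the element $1$. As $\lambda$ is dominant for $H$, this is connective by~\S\ref{ss:unipotent}. Finally, $G/H$ is affine because $H$ is reductive. So~\eqref{eqn:goal} holds for all $t$.

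\subsection{Duality}

The canonical bundles of $G/H$ and $X^H$ are equivariantly trivial. By~\eqref{eqn:jordan}, so are those of $X_t$ and $X_{t^q}$. Let $n$ be their common dimension. Then $\cO_\diag^\vee\cong\cO_\diag[-n]$, and hence $\cM_t^\vee\cong\cM_t[-n]$. The dualizing complex of $G\times X_t$ is $\cO[d+n]$. Since $\pi$ is proper, the Grothendieck duality functor $\mathbb{D}$ on $G\times G$ satisfies
\begin{equation}
\label{eqn:duality}
\mathbb{D}(\cS_t(\lambda))\cong\cS_t(-\lambda)[d].
\end{equation}

If $(\varphi,\tau)$ lies in the support of $\cS_t(\lambda)$, then the semisimple part of $\tau$ is conjugate to $t$. There are finitely many conjugacy classes of such elements $\tau$, by~\cite{lusztig}. For fixed $\tau$, the solutions $\varphi$ of $\varphi\sigma(\tau)\varphi^{-1}=\tau^q$, if there are any, form a coset of the centralizer of $\sigma(\tau)$. So the support has dimension at most $d$.

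The dual of a sheaf whose support has dimension at most $d$ lies in degrees $\geq-d$. For $\lambda$ dominant, $\cS_t(\lambda)$ is connective, so its dual also lies in degrees $\geq-d$. By~\eqref{eqn:duality}, $\cS_t(-\lambda)$ lies in degrees $\geq0$. Taking $\lambda=0$, we see that $\cS_t$ is a sheaf whose dual is concentrated in degree $-d$. Such a sheaf is Cohen--Macaulay of pure dimension $d$. This proves Theorem~\ref{thm:field}.

\subsection{Proof of Theorem~\ref{thm:intro-main}}

Let $R$ be a noetherian $\Lambda$-algebra, and let $t\in T_q(R)$. By base change and Theorem~\ref{thm:field}, the complex $\kappa\otimes_R\cS_t$ is concentrated in degree $0$ for every residue field $\kappa$ of $R$. As in~\cite[\S5.4]{ahr}, this forces flatness.

In detail, Nakayama's lemma shows that $\cS_t$ is connective. The long exact sequence obtained by applying $\kappa\otimes_R(-)$ to
\[
\tau_{<0}\cS_t\to\cS_t\to\sH^0(\cS_t)\xrightarrow{[1]}
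\]
then gives $\Tor_1^R(\kappa,\sH^0(\cS_t))=0$. So $\sH^0(\cS_t)$ is flat over $R$, by the local criterion. The same sequence now gives $\kappa\otimes_R\tau_{<0}\cS_t=0$ for all $\kappa$, whence $\tau_{<0}\cS_t=0$. Thus $\cS_t$ is an $R$-flat sheaf whose fibers are Cohen--Macaulay of pure dimension $d$.

We apply this to the two cases described in~\S\ref{ss:fixed}, where $R$ is $\Lambda$ or $\cO(T_q)$. In both, $R$ is finite and flat over $\Lambda$, hence Cohen--Macaulay of dimension $1$. So $\cS_t$ is flat over $\Lambda$, and has depth $d+1$ at every closed point of its support. These properties are preserved by the finite direct image to $G\times_\Lambda G$. Since $Z_G$ has dimension $d+1$, we conclude that $\cS^\unip$ and $\cS^\tame$ are $\Lambda$-flat maximal Cohen--Macaulay sheaves on $Z_G$.

For a field $k$ in which $q$ is invertible, the same argument applies to the artinian rings $R=k$ and $R=k\otimes_\Lambda\cO(T_q)$, with $d$ in place of $d+1$. This completes the proof of Theorem~\ref{thm:intro-main}.

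\end{document}
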